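\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ms}[1]{|\!|\!|#1|\!|\!|}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\title{Pathwise stochastic stability of the Pollicott--Ruelle gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a contact Anosov flow perturbed by small Brownian noise mixes exponentially for almost every realization of the noise, with bounds that are uniform as the noise vanishes. The rate is the deterministic one, up to the width of the classical asymptotic resonance free strip. Such uniform bounds were known after averaging over the noise. The result extends to a class of partially hyperbolic flows which contains Weyl chamber flows and frame flows of hyperbolic manifolds. For that class we also obtain resonances in an explicit strip as viscosity limits.
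\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\varphi_t=e^{tV}$ be a smooth flow on a compact connected manifold $X$ of dimension $n$. We assume that it preserves a smooth probability measure $\mu$ and is mixing. For $\eps\geq0$ let $\Phi_t$ be the stochastic flow of
\begin{equation}\label{e:sde}
dx=(V+\eps\sigma_0)\,dt+\sqrt{2\eps}\,\sum_{k=1}^m\sigma_k\circ dB_k ,
\end{equation}
where the $\sigma_k$ are smooth vector fields and the $B_k$ are independent Brownian motions. Densities are transported by the random operator $L_t=L_t^\eps$,
\[
\int_X (L_tf)\,g\,d\mu=\int_X f\,(g\circ\Phi_t)\,d\mu .
\]
Its average is a viscous semigroup:
\begin{equation}\label{e:P}
\EE L_t=e^{-itP_\eps},\qquad P_\eps=\tfrac1iV+i\eps A^*,\qquad A=\sigma_0+\textstyle\sum_k\sigma_k^2 .
\end{equation}

For Anosov flows and $A$ a Laplacian, Dyatlov--Zworski \cite{DZ} proved that the eigenvalues of $P_\eps$ converge to Pollicott--Ruelle resonances. For contact Anosov flows they also proved that the asymptotic resonance free strip of Tsujii \cite{Ts} and Nonnenmacher--Zworski \cite{NZ} persists uniformly in $\eps$. These results concern the average \eqref{e:P}, in which frequencies above $\eps^{-1/2}$ are damped. A single realization of \eqref{e:sde} damps nothing. It also preserves neither the contact structure nor, on rare occasions, the invariant cones. Our aim is to show that the gap survives for single realizations.

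We make the following assumptions.
\begin{itemize}
\item[(H1)] There are a continuous invariant splitting $TX=E_u\oplus E_c\oplus E_s$ with $0\neq V\in E_c$, a continuous metric, and $\theta>0$, such that for $t\geq0$
\[
\|d\varphi_t|_{E_s}\|\leq e^{-\theta t},\qquad \|d\varphi_{-t}|_{E_u}\|\leq e^{-\theta t},
\]
and $d\varphi_t|_{E_c}$ is an isometry.
\item[(H2)] The bundle $H=E_u\oplus E_s$ is smooth and $H+[H,H]=TX$.
\item[(N)] The lifts of $\sigma_1,\dots,\sigma_m$ to the cosphere bundle $S^*X$ span each of its tangent spaces.
\end{itemize}
Every contact Anosov flow satisfies (H1) and (H2), and other examples are given below. Condition (N) holds if the $1$-jets of the $\sigma_k$ span all $1$-jets, or all $1$-jets of divergence free fields. Every Laplacian $\Delta$ occurs as $A$ for some noise satisfying (N). To see this, take a small multiple of any family satisfying (N), write the remaining principal part as a sum of squares, and adjust $\sigma_0$.

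Let $\Gamma=H^\perp\subset T^*X$. For $(x,\xi)\in\Gamma$ define $\omega_\xi:H_x\to H_x^*$ by $\omega_\xi(W)(W')=\xi([W,W'])$. For a linear map, let $J(\bullet)$ be the product of its singular values which exceed $1$. We put
\begin{equation}\label{e:gamma0}
\gamma_0=\liminf_{t\to\infty}\frac{\log J_t}{t},\qquad
J_t=\inf_{(x,\xi)\in\Gamma,\ |\xi|=1}J\big(\omega_\xi\circ d\varphi_{-t}|_{H_{\varphi_t(x)}}\big).
\end{equation}
Then $\gamma_0\geq\theta$. For contact Anosov flows $\gamma_0$ is the minimal growth rate of the unstable Jacobian, the same constant as in \cite{DZ}.

In \S\ref{s:res} we show that, for $\gamma<\gamma_0/2$, the deterministic correlations have finite expansions in exponentials $e^{-it\lambda_j}$ with remainder $\mathcal O(e^{-\gamma t})$. We call the $\lambda_j$ resonances. For Anosov flows they are the Pollicott--Ruelle resonances in $\{\Im\lambda>-\gamma_0/2\}$. Let
\[
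\gamma_1=\min\big(\gamma_0/2,\ \inf_{\lambda_j\neq0}(-\Im\lambda_j)\big)>0 ,
\]
and let $H^N_0$ denote the functions of mean zero in $H^N(X)$.

\begin{theo}\label{t:1}
Assume {\rm(H1), (H2), (N)}, and let $0<\gamma<\gamma_1$. Then there exist $N$, $C$ and $\eps_0>0$ such that for all $0\leq\eps\leq\eps_0$
\begin{equation}\label{e:main}
\EE\ \sup_{t\geq0}\ e^{2\gamma t}\,\|L_t^\eps\|^2_{H^N_0\to H^{-N}}\leq C .
\end{equation}
\end{theo}

Thus, almost surely and simultaneously for all $t\geq0$, $f\in H_0^N$ and $g\in H^N$,
\[
\Big|\int_X f\,(g\circ\Phi_t)\,d\mu\Big|\leq \mathbf C_\eps\, e^{-\gamma t}\|f\|_{H^N}\|g\|_{H^N},\qquad \EE\,\mathbf C_\eps^2\leq C .
\]
For divergence free noise this is exponential mixing with respect to $\mu$. In general it says that any two smooth probability densities, transported by the same realization, approach each other exponentially fast. No pinching or bunching is assumed.

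The constants depend on the noise only through $m$, bounds on the derivatives of the $\sigma_k$, and the lower bound in (N). One can therefore add an independent noise of strength $\nu$ and average over it alone. By Jensen's inequality, \eqref{e:main} then holds for the stochastic transport equation with molecular diffusivity $\nu$, uniformly for $\eps+\nu$ small.

The same estimates extend the averaged results of \cite{DZ}, within the strip, beyond Anosov flows.

\begin{theo}\label{t:2}
Assume {\rm(H1), (H2), (N)}. Let $0<\gamma<\gamma_0/2$ and suppose that no resonance lies on the line $\Im\lambda=-\gamma$. Then for small $\eps>0$ the number of eigenvalues of $P_\eps$ in $\{\Im\lambda>-\gamma\}$ equals the number of resonances there, both counted with multiplicity. These eigenvalues converge to the resonances as $\eps\to0+$.
\end{theo}

Together the two theorems identify the limiting rate of mean square mixing. Let $\gamma(\eps)$ be the supremum of all $\gamma$ such that $\EE|\int f\,(g\circ\Phi_t)\,d\mu|^2=\mathcal O(e^{-2\gamma t})$ for all $f,g\in C^\infty(X)$ with $\int f\,d\mu=0$.

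\begin{theo}\label{t:3}
Assume {\rm(H1), (H2), (N)}, and either
\begin{itemize}
\item[(a)] $\gamma_1<\gamma_0/2$, or
\item[(b)] $\varphi_t$ is a contact Anosov flow with a Pollicott--Ruelle resonance on the line $\Im\lambda=-\gamma_0/2$, and $A$ is a Laplacian.
\end{itemize}
Then $\gamma(\eps)\to\gamma_1$ as $\eps\to0+$.
\end{theo}

When $A$ is a Laplacian, the description of resonances by Dyatlov--Faure--Guillarmou \cite{DFG} shows that Theorem \ref{t:3} applies to the geodesic flow of every compact hyperbolic manifold. For a surface with first nonzero Laplace eigenvalue $\nu_1$ it gives
\[
\gamma(\eps)\longrightarrow \tfrac12-\Re\sqrt{\tfrac14-\nu_1}.
\]
In particular the range of $\gamma$ in Theorem \ref{t:1} cannot be enlarged.

Exponential mixing of contact Anosov flows goes back to Dolgopyat \cite{Do} and Liverani \cite{Li}. The averaged theory of \cite{DZ} was developed by Drouot \cite{Dr} for kinetic Brownian motion and by Tao--Zworski \cite{TaZ} for enhanced dissipation. For a fixed nondegenerate noise, almost sure mixing was proved by Dolgopyat--Kaloshin--Koralov \cite{DKK}. Spectral gaps in negative Sobolev spaces were obtained by Bedrossian--Flynn--Punshon-Smith \cite{BFP} and DeWitt--Dolgopyat \cite{DD}, and their stability by Agresti--Cooperman--Flynn \cite{ACF}. The rates in those works depend on the noise, and the results give no control as it vanishes.

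Closest to Theorem \ref{t:1} are two results which do allow a neutral direction in the unperturbed system. Nakano--Wittsten \cite{NW} prove pathwise decay for random perturbations of partially expanding skew products on $\mathbb T^2$. Tsujii--Zhang \cite{TsZ} treat all small deterministic perturbations of the time one map of a generic volume preserving Anosov flow in dimension three.

The proof uses wave packets \cite{CF} and an escape function centered at $\Gamma$, following Tsujii \cite{Ts} and Faure--Tsujii \cite{FT}; see also \cite{NZ}. The function is discontinuous across cones, as in Baladi--Tsujii \cite{BT}. At frequency $\lambda$ we resolve $\Gamma$ only up to the scale $\lambda^{1/2}+\eps^{1/2}\lambda$.

The main new estimate is Lemma \ref{l:core}. It starts from an averaging along $H$, a device familiar from \cite{Do,Li}. For $\eps\lambda\leq1$ the translates of a packet are orthogonal because of the uncertainty principle. For $\eps\lambda\geq1$ they are orthogonal in the mean because the noise gives them random phases. Both mechanisms yield the factor $J_T^{-1/2}$. A perturbation argument in the spirit of Keller--Liverani \cite{KL} then controls times up to any multiple of $\log(1/\eps)$. To reach all times we change the function space and use Egorov's theorem in the mean, as in \cite{BFP,DD}.

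We do not treat degenerate noise or Anosov flows with nonsmooth $E_u\oplus E_s$. We also do not prove that the almost sure rate is no better than the mean square rate.

\smallsection{Examples}
Products of flows satisfying (H1) and (H2) satisfy them as well.

Next, let $X$ be the quotient of a connected semisimple group, with finite center and no compact factors, by a cocompact lattice. Let $\operatorname{ad}V$ be diagonalizable over $\RR$ and nonzero on each simple factor. The flow is mixing by Moore's theorem \cite{Mo}, and (H1) holds with $E_c=\ker\operatorname{ad}V$. The Killing form identifies $\Gamma$ with $E_c$, and $\omega_\xi=0$ means that $\xi$ commutes with $H$. Since $H$ generates the Lie algebra, this forces $\xi=0$, so (H2) holds.

This covers Weyl chamber flows and frame flows of hyperbolic manifolds. For frame flows in dimension at least three one finds $\gamma_0=2$. In dimension three the resulting strip is that of Guillarmou--K\"uster \cite{GK}.

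\section{Preliminaries}

\smallsection{Notation}
An unlabeled norm is an $L^2$ norm. Sobolev norms are defined using $\jb D=(1-\operatorname{div}_\mu\nabla)^{1/2}$. For a random operator $U$ we put
\[
\ms U=\sup_{\|f\|=1}\big(\EE\|Uf\|^2\big)^{1/2}.
\]
This is a norm, and $\ms{UU'}\leq\ms U\,\ms{U'}$ when $U$ and $U'$ are independent. The Schur norm of a kernel $k$ is the larger of $\sup_z\int|k(z',z)|\,dz'$ and $\sup_{z'}\int|k(z',z)|\,dz$. It is submultiplicative and bounds the operator norm.

We embed $X$ in $\RR^{n'}$ and regard points $z=(x,\xi)\in T^*X$ as elements of $X\times\RR^{n'}$. For a diffeomorphism $\Psi$ we write $L_\Psi$ for the pushforward of densities, and $\hat\Psi(x,\xi)=(\Psi(x),{}^Td\Psi(x)^{-1}\xi)$. Lifts of vector fields to $T^*X$ are also marked by hats.

\subsection{Dynamics}
Let $u(z)$, $s(z)$, $w(z)$ be the norms of the restrictions of $\xi$ to $E_s$, $E_u$, $E_c$, and put $p=\max(u,s)$. Then $\Gamma=\{p=0\}$ and
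\begin{equation}\label{e:usw}
u\circ\hat\varphi_1\geq e^{\theta}u,\qquad s\circ\hat\varphi_1\leq e^{-\theta}s,\qquad w\circ\hat\varphi_1=w .
\end{equation}
We say that $z'$ is \emph{$e$-close} to $z$ if $|x-x'|+|\xi-\xi'|/\jb\xi\leq e$. In that case, as $e\to0$,
\begin{equation}\label{e:cont}
\begin{split}
|u(z')-u(z)|+|s(z')-s(z)|&\leq Ce\jb\xi+o(1)\,p(z),\\
|w(z')-w(z)|&\leq o(1)\jb\xi .
\end{split}
\end{equation}
The first inequality holds because $\xi\mapsto\xi|_H$ is smooth, and $u,s$ are continuous seminorms on $H^*$.

By invariance and (H1), $\omega_\xi$ vanishes on $E_s\times E_s$ and on $E_u\times E_u$. By (H2) it is nonzero for $\xi\neq0$, so it is nonzero on $E_s$. Since $J(\bullet)=\max_{k\geq0}\|\wedge^k\bullet\|$ is submultiplicative,
\begin{equation}\label{e:J}
ce^{\theta t}\leq J_t\leq C\inf_X|\det d\varphi_{-t}|_{E_s}| .
\end{equation}
If every $\omega_\xi$ with $\xi\neq0$ is invertible, the last two quantities are comparable. As $\mu$ is invariant, they are then comparable to the minimal unstable Jacobian.

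\subsection{Stochastic flows}
Let $d_k(\Psi,\Psi')$ be the sum of the $C^k$ distances between two diffeomorphisms and between their inverses. The standard moment bounds for stochastic flows \cite[Chapter 4]{Ku} give, for all $k$ and $q\geq1$,
\begin{equation}\label{e:mom}
\EE\sup_{0\leq t\leq1}d_k(\Phi_t,\varphi_t)^q\leq C_{k,q}\,\eps^{q/2},\qquad 0\leq\eps\leq1 .
\end{equation}
The maps $\Phi^{(j)}=\Phi_j\circ\Phi_{j-1}^{-1}$, $j\geq1$, are independent and identically distributed. Hence each moment of $\|\Phi_t^{\pm1}\|_{C^k}$, and of the norm of $L_t$ on any Sobolev space, is at most $Ce^{Ct}$.

For a large $k$, to be fixed in Proposition \ref{p:high}, put
\[
\mathcal G_j=\{d_k(\Phi^{(j)},\varphi_1)\leq\eps^{1/3}\},\qquad Y_j=1+\eps^{-1/2}d_1(\Phi^{(j)},\varphi_1),
\]
with $Y_j=1$ if $\eps=0$. Then $\PP(\mathcal G_j^c)=\mathcal O(\eps^\infty)$, and each moment of $Y_j$ is bounded uniformly in $\eps$.

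\subsection{Wave packets}
Put
\[
D(z,z')=1+\lambda^{1/2}|x-x'|+\lambda^{-1/2}|\xi-\xi'|,\qquad\lambda=\min(\jb\xi,\jb{\xi'}).
\]
Then $\jb\xi/\jb{\xi'}\leq D(z,z')$, and $\sup_z\int D(z,z')^{-M}dz'<\infty$ for large $M$.

A \emph{packet at $z$} of order $M$ is a function $e^{i\ell}a$ on $X$ with $\ell$ real, $d\ell(x)=\xi$, $\|\ell\|_{C^{M+1}}\leq C\jb\xi$, and
\[
|\nabla^ja(y)|\leq C\jb\xi^{n/4+j/2}\big(1+\jb\xi^{1/2}|x-y|\big)^{-M},\qquad j\leq M .
\]
The order is always taken as large as the application requires. Two properties follow from the definition.
\begin{itemize}
\item[(P1)] $L_\Psi$ maps packets at $z$ to packets at $\hat\Psi(z)$, with constants depending on finitely many derivatives of $\Psi^{\pm1}$.
\item[(P2)] A vector field $W$ maps a packet at $z$ to $|\xi(W(x))|+\jb\xi^{1/2}$ times a packet at $z$.
\end{itemize}

\begin{lemm}\label{l:orth}
Packets $f,f'$ at $z,z'$ of sufficiently high order satisfy $|\langle f,f'\rangle|\leq C_MD(z,z')^{-M}$.
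\end{lemm}

\begin{proof}
Let $\lambda=\jb\xi\leq\lambda'=\jb{\xi'}$ and let $D=D(z,z')$ be large. Up to an error $\mathcal O(D^{-M})$, we can cut the integral off smoothly to the set where $|y-x|\leq D^{1/4}\lambda^{-1/2}$ and $|y-x'|\leq D^{1/4}\lambda'^{-1/2}$. If this set is nonempty, then $|\xi-\xi'|\geq D\lambda^{1/2}/2$. Since $\lambda'\leq\lambda+|\xi-\xi'|$, it follows that $|\xi-\xi'|\geq c(D\lambda')^{1/2}$. The same lower bound holds for $|d(\ell-\ell')|$ on the set, so each integration by parts gains $D^{-1/2}$.
\end{proof}

By the Schur test, $\|\int F(z)f_z\,dz\|\leq C\|F\|$ whenever the $f_z$ are packets at $z$ with uniform constants.

We now construct a frame. Take finitely many charts in which $\mu$ is Lebesgue measure, and cutoffs $\chi_i$ in these charts with $\sum\chi_i^2=1$. Take $\chi\in C_c^\infty(\RR^n)$ with small support and $\int\chi\neq0$, and put
\[
e^0_{x,\xi}(y)=\jb\xi^{n/4}e^{i\xi\cdot(y-x)}\chi\big(\jb\xi^{1/2}(y-x)\big).
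\]
On $\RR^n$ the operator $f\mapsto\int\langle f,e^0_z\rangle e^0_z\,dz$ is the Fourier multiplier $B$ with symbol
\[
b(\eta)=\int\jb\xi^{-n/2}\big|\hat\chi\big(\jb\xi^{-1/2}(\eta-\xi)\big)\big|^2d\xi .
\]
We have $b\geq c$ and $|\partial^\alpha b|\leq C_\alpha\jb\eta^{-|\alpha|/2}$. Hence $e_z=\chi_ie^0_z$ and $\tilde e_z=\chi_iB^{-1}e^0_z$ are packets at $z$ of every order.

Let $Z$ be the disjoint union of the cotangent bundles of suitable neighborhoods of the sets $\operatorname{supp}\chi_i$. We regard points of $Z$ as points of $T^*X$, and define
\[
\mathcal Tf(z)=\langle f,e_z\rangle,\qquad SF=\int_ZF(z)\tilde e_z\,dz .
\]
Then $S\mathcal T=I$. By Plancherel's theorem, for every real $a$ the operators
\begin{equation}\label{e:sob}
\jb\xi^a\mathcal T:H^a\to L^2(Z),\qquad S\jb\xi^{-a}:L^2(Z)\to H^a
\end{equation}
are bounded. By (P1) and Lemma \ref{l:orth}, the kernel of $\mathcal TL_\Psi S$ satisfies
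\begin{equation}\label{e:ker}
|\mathcal TL_\Psi S(z',z)|\leq C_M\,D(\hat\Psi(z),z')^{-M}.
\end{equation}

\section{An escape function adapted to the noise}

For a parameter $r\geq1$ put
\[
h(z)=\jb\xi^{1/2}+\eps^{1/2}\jb\xi,\qquad q(z)=1+\frac{p(z)}{r\,h(z)},\qquad \mathcal N=\{p\leq w\}.
\]
Let $\iota(z)=1$ if $s(z)>u(z)$, and $\iota(z)=-1$ otherwise. The escape function is
\begin{equation}\label{e:G}
G(z)=\begin{cases}q(z)^{\iota(z)},&z\in\mathcal N,\\ \jb\xi^{\iota(z)},&z\notin\mathcal N.\end{cases}
\end{equation}
On $\mathcal N$ we have $c\jb\xi^{-1/2}\leq G\leq C\jb\xi^{1/2}$.

We call $z_0,\dots,z_T$ an \emph{$(\eta,R)$-chain} if $\jb{\xi_0}\geq1/\eta$ and each $z_{j+1}$ is $\min\big(\eta,Rr\,h(z_j)/\jb{\xi_j}\big)$-close to $\hat\varphi_1(z_j)$.

\begin{lemm}\label{l:chain}
There is a constant $C$, and for each $T\geq1$ there is $\eta_T>0$, such that for all $r,R\geq1$, $0\leq\eps\leq1$, and all $(\eta_T,R)$-chains,
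\begin{equation}\label{e:chain}
\frac{G(z_T)}{G(z_0)}\leq Ce^{-\theta T/2}+\frac{CR^3}{\max(q(z_0),q(z_T))}.
\end{equation}
The last term is needed only if $z_0,z_T\in\mathcal N$. In that case $C^{-1}\leq\jb{\xi_T}/\jb{\xi_0}\leq C$.
\end{lemm}

\begin{proof}
Here $o(1)$ refers to $\eta\to0$ with $T$ fixed, and $C$ does not depend on $T$. Write $u_j=u(z_j)$, and so on. All the $|\xi_j|$ are comparable up to a factor depending on $T$. By \eqref{e:usw} and \eqref{e:cont}, for $i\leq j$,
\begin{equation}\label{e:rough}
u_i\leq e^{-\theta(j-i)}u_j,\qquad s_j\leq e^{-\theta(j-i)}s_i,\qquad w_i=w_j,
\end{equation}
up to errors $o(1)|\xi_0|$.

If $z_0\notin\mathcal N$ and $\iota(z_0)=-1$, then \eqref{e:rough} shows that $z_T$ has the same two properties and that $\jb{\xi_T}\geq ce^{\theta T}\jb{\xi_0}$. If $z_T\notin\mathcal N$ and $\iota(z_T)=1$, then $z_0$ has the same two properties and $\jb{\xi_0}\geq ce^{\theta T}\jb{\xi_T}$. In both cases the ratio in \eqref{e:chain} is at most $Ce^{-\theta T}$. In every other case with an endpoint outside $\mathcal N$, the ratio is at most $C_T\jb{\xi_0}^{-1/2}=o(1)$.

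Suppose now that $z_0,z_T\in\mathcal N$. By \eqref{e:rough}, every $|\xi_j|$ is comparable to $w_0$ with constants independent of $T$. We may therefore replace each $rh(z_j)$ by $\rho=rh(z_0)$, and we put $q_j=1+p_j/\rho$.

By \eqref{e:cont}, the error in $u$ and $s$ at step $j$ is at most $CR\rho+o(1)p_j$. In particular $p_j\leq C_T(\min(p_0,p_T)+R\rho)$. Summing geometric series gives
\[
u_0\leq e^{-\theta T/2}p_T+CR\rho,\qquad s_T\leq e^{-\theta T/2}p_0+CR\rho .
\]
Thus
\begin{align*}
\iota_0=-1\ &\Longrightarrow\ q_0\leq e^{-\theta T/2}q_T+CR,\\
\iota_T=1\ &\Longrightarrow\ q_T\leq e^{-\theta T/2}q_0+CR .
\end{align*}
The ratio is comparable to $q_T^{\iota_T}q_0^{-\iota_0}$, and there are four cases.
\begin{itemize}
\item If $(\iota_0,\iota_T)=(1,-1)$, it is $1/(q_0q_T)$.
\item If $(\iota_0,\iota_T)=(-1,1)$, then $q_0,q_T\leq CR$ and it is at most $CR^2$.
\item If $(\iota_0,\iota_T)=(-1,-1)$, it is at most $e^{-\theta T/2}+CR/q_T$, and $q_0\leq CRq_T$.
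\item The case $(1,1)$ is symmetric to the previous one.
\end{itemize}
In each case \eqref{e:chain} follows.
\end{proof}

\begin{lemm}\label{l:temp}
For small $\eps$, on the event $\mathcal G_j$, and uniformly in $r\geq1$,
\[
G(z')/G(z)\leq C\,Y_j^4\,D(\hat\Phi^{(j)}(z),z')^4\qquad\text{for all }z,z' .
\]
\end{lemm}

\begin{proof}
Let $D=D(\hat\Phi^{(j)}(z),z')$ and fix a small $c>0$. If $D\leq c\jb\xi^{1/2}$, then
\begin{equation}\label{e:close}
z'\ \text{ is }\ C\big(Y_j\eps^{1/2}+D\jb\xi^{-1/2}\big)\text{-close to }\hat\varphi_1(z).
\end{equation}
So $z,z'$ is an $(\eta_1,CY_jD)$-chain, and Lemma \ref{l:chain} applies. Otherwise $\jb\xi,\jb{\xi'}\leq CD^2$, and the ratio is at most $C\jb\xi\jb{\xi'}\leq CD^4$.
\end{proof}

\section{Microlocal bounds on the random propagator}

The escape function gives no decay on the \emph{core}
\[
\mathcal C=\{z\in\mathcal N:\ p(z)\leq r^2h(z)\}.
\]
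Put $\mathcal C_\lambda=\mathcal C\cap\{\lambda\leq\jb\xi<2\lambda\}$. Fix smooth sections $W_1,\dots,W_l$ of $H$ which span it everywhere. For $v\in\RR^l$ write $W_v=\sum v_iW_i$. Let $y(z)=(\xi(W_i(x)))_i\in\RR^l$, so that $|y|$ is comparable to $p$.

\begin{lemm}\label{l:core}
Fix $M$ and $C_1$. There are $C_M$ and $r_0$ with the following property. Let $T\geq1$ and $r\geq r_0$. If $\lambda$ is large and $\eps\geq0$ is small, depending on $T,r,M,C_1$, and if $C_1^{-1}\leq\lambda'/\lambda\leq C_1$, then
\begin{equation}\label{e:core}
\ms{\one_{\mathcal C_{\lambda'}}\mathcal TL_TS\,\one_{\mathcal C_\lambda}}\leq C_M\big(r^{3l}J_T^{-1/2}+r^{-M}\big).
\end{equation}
\end{lemm}

\begin{proof}
In this proof $c$, $C$, $C_M$ do not depend on $T$ or $r$. The symbols $\mathcal O$ and $o$ may depend on them, and $o(1)$ refers to $\lambda\to\infty$, $\eps\to0$. We put
\[
h=\lambda^{1/2}+\eps^{1/2}\lambda,\qquad\beta=(r^3h)^{-1},
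\]
so that $\beta\leq\lambda^{-1/2}$ and $\beta\eps^{1/2}\leq\lambda^{-1}$.

Let $\Omega=\{d_{k'}(\Phi_T,\varphi_T)\leq R'\eps^{1/2}\}$, where $k'$ is large depending on $M$. By \eqref{e:mom} we can choose $R'$, independent of $\eps$, so that both $\PP(\Omega^c)$ and $\EE(\one_{\Omega^c}\|L_T\|^2)$ are at most $r^{-2M}$. It is then enough to work on $\Omega$. There $\|L_T\|\leq2$ for small $\eps$, since $\varphi_T$ preserves $\mu$. Let $F$ be supported in $\mathcal C_\lambda$ with $\|F\|=1$, and put $f=SF$.

\smallskip\noindent
1. \emph{Averaging.} Take a real $\psi\in C_c^\infty(\{|v|<1\})$ with integral $1$ whose moments of orders $1,\dots,M-1$ vanish. Let $F'$ be supported in $\mathcal C_{\lambda'}$ with $\|F'\|=1$, and put $g=\mathcal T^*F'$. By (P2), $\|W_v^Mg\|\leq C_M(r^2h)^M$ for $|v|\leq1$. Taylor's formula gives
\[
\Big\|g-\int\psi(v)\,g\circ e^{\beta W_v}\,dv\Big\|\leq C_Mr^{-M}.
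\]
Let $\Psi_v=\exp(\beta\,\Phi_T^*W_v)$. Then $e^{\beta W_v}\circ\Phi_T=\Phi_T\circ\Psi_v$, and hence
\[
\langle L_Tf,g\circ e^{\beta W_v}\rangle=\langle L_{\Psi_v}f,g\circ\Phi_T\rangle .
\]
Taking the supremum over $F'$ we obtain
\begin{equation}\label{e:avg}
\|\one_{\mathcal C_{\lambda'}}\mathcal TL_Tf\|\leq C\Big\|\int\psi(v)L_{\Psi_v}f\,dv\Big\|+C_Mr^{-M}.
\end{equation}

\smallskip\noindent
2. \emph{The noise acts by a phase.} Let $\Psi^0_v=\exp(\beta\,\varphi_T^*W_v)$. On $\Omega$, in local coordinates and with as many derivatives as needed,
\[
(\Psi_v^0)^{-1}\circ\Psi_v=\mathrm{id}+\beta(\Phi_T^*W_v-\varphi_T^*W_v)+\mathcal O(\beta^2\eps^{1/2})=\mathrm{id}+\mathcal O(\lambda^{-1}).
\]
Apply this map to a packet $e^{i\ell}a$ at $z\in\mathcal C_\lambda$. The amplitude changes by $\mathcal O(\lambda^{-1/2})$ times an amplitude of the same type. The phase changes by a function with bounded derivatives, whose value at $x$ is $-\vartheta_v(z)+\mathcal O(\lambda^{-1/2})$. Here
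\[
\vartheta_v(z)=\beta\,\xi(\Phi_T^*W_v-\varphi_T^*W_v)=\beta\,v\cdot\big(y(\hat\Phi_T(z))-y(\hat\varphi_T(z))\big),
\]
which is linear in $v$. Therefore, in $L^2$,
\[
L_{\Psi_v}f=\int e^{-i\vartheta_v(z)}F(z)\,\tilde e_{z,v}\,dz+o(1),\qquad \tilde e_{z,v}=L_{\Psi_v^0}\tilde e_z .
\]
The function $\tilde e_{z,v}$ is a packet at $z_v=\hat\Psi^0_v(z)$. Since $\Psi_v^0\to\mathrm{id}$ in $C^\infty$, its constants do not depend on $T$.

For $z,z'\in\mathcal C_\lambda$ we have $D(z,z_v)=\mathcal O(1)$ and, on $\Omega$,
\[
\vartheta_{v'}(z')-\vartheta_{v'}(z)=\mathcal O\big(\lambda^{-1/2}D(z,z')\big).
\]
We expand the square, take the expectation, and use $2|F(z)F(z')|\leq|F(z)|^2+|F(z')|^2$ together with the symmetry $(z,v)\leftrightarrow(z',v')$. With Lemma \ref{l:orth} this gives, for a large $M'=M'(M)$,
\begin{equation}\label{e:square}
\EE\,\one_\Omega\Big\|\int\psi(v)L_{\Psi_v}f\,dv\Big\|^2\leq C_M\sup_{z\in\mathcal C_\lambda}\iint_{|v|,|v'|\leq1}I(z,v,v')\,dv\,dv'+o(1),
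\end{equation}
where
\[
I(z,v,v')=\big(|\EE\,e^{-i\vartheta_{v-v'}(z)}|+r^{-2M}\big)\int_{\mathcal C_\lambda}D(z_v,z'_{v'})^{-M'}dz' .
\]
The map $z'\mapsto z'_{v'}$ preserves volume, so $I\leq C$.

\smallskip\noindent
3. \emph{The exceptional set.} Define $\mathcal A_z:\RR^l\to\RR^l$ by
\[
\mathcal A_zv=\lambda^{-1}\big(\xi([\varphi_T^*W_v,W_i](x))\big)_i .
\]
Since $r^2h=o(\lambda)$, each $z\in\mathcal C_\lambda$ is $o(1)$-close to a point $(x,\tilde\xi)\in\Gamma$. Up to $o(1)$, the components of $\mathcal A_zv$ are then $\lambda^{-1}\omega_{\tilde\xi}(\varphi_T^*W_v)(W_i)$. Consequently
\[
J(\mathcal A_z)\geq cJ_T,\qquad|\mathcal A_zv|\leq C|\varphi_T^*W_v(x)|+o(1)\quad(|v|\leq2).
\]
The set $\Sigma_z=\{|v|\leq2:|\mathcal A_zv|\leq r^6\}$ therefore has measure at most $Cr^{6l}/J_T$. In view of \eqref{e:avg} and \eqref{e:square}, it remains to prove that
\begin{equation}\label{e:goal}
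I(z,v,v')\leq C_Mr^{-2M}+o(1)\qquad\text{if }v-v'\notin\Sigma_z .
\end{equation}

\smallskip\noindent
4. \emph{The case $\eps\lambda\leq1$.} Now $h\leq2\lambda^{1/2}$. Expanding $\xi((\Psi^0_v)^*W_i)$ in $\beta$ gives
\[
y(z_v)=y(z)+\beta\lambda\,\mathcal A_zv+\mathcal O(1),\qquad|y(z)|\leq Cr^2\lambda^{1/2},
\]
and the same holds for $z',v'$. Suppose that $D(z_v,z'_{v'})\leq r^3$. Then $D(z,z')=\mathcal O(1)$, so $\mathcal A_{z'}=\mathcal A_z+o(1)$. As $\beta\lambda\geq\lambda^{1/2}/(2r^3)$ and $r\geq r_0$,
\[
C\lambda^{1/2}D(z_v,z'_{v'})\geq|y(z_v)-y(z'_{v'})|\geq cr^3\lambda^{1/2}.
\]
Hence $D(z_v,z'_{v'})\geq cr^3$ for every $z'\in\mathcal C_\lambda$, and \eqref{e:goal} follows.

\smallskip\noindent
5. \emph{The case $\eps\lambda\geq1$.} Now $\beta\eps^{1/2}\lambda\geq1/(2r^3)$. Let $\bar v=v-v'$, so that $|\varphi_T^*W_{\bar v}(x)|\geq cr^6$. The function $H_t=\bar v\cdot y\circ\hat\varphi_{T-t}$ is the symbol of the vector field $\varphi_{T-t}^*W_{\bar v}$, and $\partial_tH_t+\hat VH_t=0$. We apply It\^o's formula to $H_t(\hat\Phi_t(z))$ and use \eqref{e:mom}. This gives, in $L^2(\PP)$,
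\[
\vartheta_{\bar v}(z)=\beta\sqrt{2\eps}\,\sum_k\int_0^T(\hat\sigma_kH_t)(\hat\varphi_t(z))\,dB_k(t)+o(1).
\]
The integrands are deterministic, so the main term is a centered Gaussian.

On $\Gamma$ the function $H_t$ vanishes, and so does its radial derivative. Therefore (N) gives, at $\hat\varphi_t(x,\tilde\xi)$ and for $0\leq t\leq1$,
\[
\sum_k|\hat\sigma_kH_t|^2\geq c\lambda^2|\partial_\xi H_t|^2\geq c\lambda^2|\varphi_T^*W_{\bar v}(x)|^2\geq c\lambda^2r^{12}.
\]
Passing from $(x,\tilde\xi)$ to $z$ changes the left side by $o(\lambda^2)$. The variance is thus at least $c\beta^2\eps\lambda^2r^{12}\geq cr^6$, and
\[
|\EE\,e^{-i\vartheta_{\bar v}(z)}|\leq e^{-cr^6}+o(1).
\]
This proves \eqref{e:goal}.
\end{proof}

We now combine the core estimate with the escape function. On $L^2(Z)$ define
\begin{equation}\label{e:K}
K_\eps=\one_{\mathcal G}\,G^N\mathcal TL_TS\,G^{-N},\qquad\mathcal G=\mathcal G_1\cap\dots\cap\mathcal G_T .
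\end{equation}
Put $K_\eps^\flat=K_\eps\one_{\jb\xi<\Lambda}$ and $K_\eps^\sharp=K_\eps\one_{\jb\xi\geq\Lambda}$.

\begin{prop}\label{p:high}
For every $\gamma<\gamma_0/2$ there exist $N,T,r,k,\Lambda$ such that, for all small $\eps\geq0$,
\[
\ms{K_\eps}\leq C,\qquad\ms{K_\eps^\sharp}\leq e^{-\gamma T}.
\]
\end{prop}

\begin{proof}
Take $0<\delta<\theta/2$ with $\gamma<\gamma_0/2-(3l+1)\delta$, and put $r=e^{\delta T}$. We shall choose $N$, then $M$ and $k$, then $T$, and finally $\Lambda$ and the bound on $\eps$.

Since $S\mathcal T=I$, the kernel of $\mathcal TL_TS$ is an integral over paths $z_0,\dots,z_T$ of the product of the kernels $k_j(z_j,z_{j-1})$ of $\mathcal TL_{\Phi^{(j)}}S$. Write $D_j=D(\hat\Phi^{(j)}(z_{j-1}),z_j)$. By \eqref{e:ker} and Lemma \ref{l:temp}, the following Schur norm bounds hold on $\mathcal G_j$:
\begin{itemize}
\item $C_0$ for $k_j$;
\item $C_NY_j^{4N}$ for $G^Nk_jG^{-N}$;
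\item $C_{N,M}r^{-M}Y_j^{4N}$ for the part of $G^Nk_jG^{-N}$ where $D_j>r$.
\end{itemize}
Here $C_0$ does not depend on $N$ or $M$, $C_N$ does not depend on $M$, and none of the constants depends on $T$. The second bound gives $\ms{K_\eps}\leq C$.

Call a path with $\jb{\xi_0}\geq\Lambda$ \emph{tame} if $D_j\leq r$ and $Y_j\leq r$ for all $j$. By \eqref{e:close}, a tame path is an $(\eta_T,C)$-chain once $\Lambda$ is large and $\eps$ is small.

For dyadic $\lambda$ and integer $i$ let
\[
\mathcal C_{\lambda,i}=\mathcal C_\lambda\cap\{2^i\leq G<2^{i+1}\}.
\]
Only $\mathcal O(T)$ values of $i$ occur. Take $\Lambda$ dyadic. Call a pair $(z_0,z_T)\in\mathcal C_{\lambda,i}\times\mathcal C_{\lambda',i'}$ \emph{principal} if $\lambda\geq\Lambda$, $C_1^{-1}\leq\lambda'/\lambda\leq C_1$ and $i'\leq i+C_1$.

By Lemma \ref{l:chain} we can fix $C_1$ so that the endpoints of a tame path form a principal pair whenever both lie in $\mathcal C$. For any other tame path the same lemma gives $G(z_T)/G(z_0)\leq C/r$, because $q>r$ on $\mathcal N\setminus\mathcal C$.

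Split the kernel of $K_\eps^\sharp$ according to whether the pair of endpoints is principal. We bound the nonprincipal part by taking absolute values in the path integral. Using independence and $\one_{Y_j>r}\leq r^{-M}Y_j^M$, its $\ms\bullet$-norm is at most
\begin{equation}\label{e:nonp}
(C/r)^NC_0^T+C_{N,M}\,T\,r^{-M}(C_N')^T ,
\end{equation}
where $C_N'$ does not depend on $M$ or $T$.

The principal part is a sum of $\mathcal O(T^2)$ operators, indexed by $i$, $i'$ and $\lambda'/\lambda$. Each of them is an orthogonal sum over $\lambda$, and on each the ratio of weights is at most $C^N$. By Lemma \ref{l:core}, its $\ms\bullet$-norm is at most
\begin{equation}\label{e:prin}
C_{N,M}\,T^2\big(r^{3l}J_T^{-1/2}+r^{-M}\big).
\end{equation}
Choose $N$ with $C_0e^{-N\delta}<e^{-\gamma_0}$, and then $M$ with $\max(1,C_N')e^{-M\delta}<e^{-\gamma_0}$. For large $T$ we have $J_T\geq e^{(\gamma_0-\delta)T}$, and the sum of \eqref{e:nonp} and \eqref{e:prin} is less than $e^{-\gamma T}$.
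\end{proof}

\section{Resonances as viscosity limits}\label{s:res}

Fix the parameters given by Proposition \ref{p:high} for some $\gamma'<\gamma_0/2$, and put
\[
\mathcal T_\eps=G^N\mathcal T,\qquad S_\eps=SG^{-N}.
\]
By \eqref{e:sob}, $\mathcal T_\eps:H^N\to L^2(Z)$ and $S_\eps:L^2(Z)\to H^{-N}$ are uniformly bounded. The function $G$ converges locally uniformly as $\eps\to0$, so both operators converge in norm if we give up one derivative. By \eqref{e:mom}, $\EE\|L_T^\eps-L_T^0\|^2_{H^{a+1}\to H^a}\to0$ for every $a$. It follows that for every $\Lambda'$
\begin{equation}\label{e:conv}
\ms{(K_\eps-K_0)\one_{\jb\xi<\Lambda'}}+\ms{\one_{\jb\xi<\Lambda'}(K_\eps-K_0)}\longrightarrow0 .
\end{equation}
In particular $\EE\|(K_\eps-K_0)F\|^2\to0$ for each $F$. The operator $K_0^\flat$ factors through $H^{N+1}\subset H^N$, so it is compact. Hence the essential spectral radius of $K_0$ is at most $e^{-\gamma'T}$.

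\begin{prop}\label{p:res}
Let $0<\gamma<\gamma'$ and assume that $K_0$ has no eigenvalue on the circle $|\zeta|=e^{-\gamma T}$. Let $\hat\Pi_0$ be its spectral projector for the exterior of that circle, and put $\Pi_0=S_0\hat\Pi_0\mathcal T_0$. Then $E_0=\Pi_0C^\infty(X)$ is finite dimensional and invariant under $V$, and
\begin{equation}\label{e:exp}
L_t^0=L_t^0\Pi_0+\mathcal O(e^{-\gamma t})_{H^N\to H^{-N}} .
\end{equation}
Moreover $S_0:\operatorname{Ran}\hat\Pi_0\to E_0$ is an isomorphism intertwining $K_0$ and $L_T^0$.
\end{prop}

\begin{proof}
We have $S_0K_0=L_T^0S_0$ and $L^0_{jT}=S_0K_0^j\mathcal T_0$. This gives \eqref{e:exp} for $t=jT$, and hence for all $t\geq0$.

For large $|\zeta|$,
\[
S_0(\zeta-K_0)^{-1}\mathcal T_0=\sum_{j\geq0}\zeta^{-j-1}L^0_{jT}.
\]
This operator commutes with every $L_t^0$ as a map $C^\infty\to\mathcal D'$. The same is then true of its meromorphic continuation, and of $\Pi_0$, which is a sum of its residues. So $E_0$ is invariant under $V$.

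The operator $K_0=\mathcal T_0L_T^0S_0$ is invertible on $\operatorname{Ran}\hat\Pi_0$, so $S_0$ is injective there. Finally, $K_0F\in\mathcal T_0C^\infty$ for every $F$ of bounded support, and such $F$ are dense. Therefore $\hat\Pi_0\mathcal T_0C^\infty=\operatorname{Ran}\hat\Pi_0$.
\end{proof}

The \emph{resonances} in $\{\Im\lambda>-\gamma\}$ are the eigenvalues of $V/i$ on $E_0$. By \eqref{e:exp} they are the poles of the Laplace transforms of correlations. So they do not depend on the choices made, and for Anosov flows they agree with Pollicott--Ruelle resonances. Since the flow is mixing, the only resonance with $\Im\lambda\geq0$ is $0$, and it is simple. Thus $\gamma_1>0$.

\begin{proof}[Proof of Theorem \ref{t:2}]
Take $\gamma'\in(\gamma,\gamma_0/2)$ and put $Q_\eps=\mathcal T_\eps e^{-iTP_\eps}S_\eps$. For $\eps>0$ this operator is compact. The map $S_\eps$ takes its generalized eigenspaces with nonzero eigenvalues isomorphically onto those of $e^{-iTP_\eps}$. We claim that
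\begin{equation}\label{e:Q}
Q_\eps=(\EE K_\eps)\one_{\jb\xi\leq1/\eps}+\mathcal O(\eps^\infty).
\end{equation}

Indeed, $S_\eps\one_{\jb\xi\leq1/\eps}$ maps into $H^N$ with norm $\mathcal O(\eps^{-2N})$, while $\EE(\one_{\mathcal G^c}L_T)=\mathcal O(\eps^\infty)$ on $H^N$. On the other hand, for every $a>0$ the operator $S_\eps\one_{\jb\xi>1/\eps}$ maps into $H^{-N-a}$ with norm $\mathcal O(\eps^a)$. The parabolic energy estimate gives
\[
e^{-iTP_\eps}=\mathcal O(\eps^{-N-a/2}):H^{-N-a}\to H^N .
\]
This proves \eqref{e:Q}.

Let $R_\eps=(\EE K^\sharp_\eps)\one_{\jb\xi\leq1/\eps}$. Then $\|R_\eps\|\leq e^{-\gamma'T}$. By \eqref{e:conv} and \eqref{e:Q}, $Q_\eps-R_\eps\to K_0^\flat$ in norm, and $R_\eps\to K_0^\sharp$ strongly together with the adjoints. On the circle $|\zeta|=e^{-\gamma T}$ write
\[
\zeta-Q_\eps=(\zeta-R_\eps)\big(I-(\zeta-R_\eps)^{-1}(Q_\eps-R_\eps)\big).
\]
Since $K_0^\flat$ is compact, the second factor converges in norm, and its limit is invertible. For the same reason $(\zeta-Q_\eps)^{-1}-(\zeta-R_\eps)^{-1}$ converges in norm. Integrating over the circle, we see that the exterior spectral projector of $Q_\eps$ converges in norm to $\hat\Pi_0$.

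Let $E_\eps$ be the sum of the generalized eigenspaces of $P_\eps$ with $\Im\lambda>-\gamma$. We have shown that $E_\eps$ has a basis which converges in $H^{-N-1}$ to a basis of $E_0$. Also $P_\eps\to V/i$ in norm as operators $H^{-N-1}\to H^{-N-3}$. Hence the matrix of $P_\eps|_{E_\eps}$ converges to that of $(V/i)|_{E_0}$.
\end{proof}

\section{Pathwise stability}

We begin with logarithmic times, during which the events $\mathcal G_j$ all occur with overwhelming probability.

\begin{lemm}\label{l:short}
For $0<\gamma<\gamma_1$ there are $N$ and $C$ with the following property. For every $K$ there is $\eps(K)>0$ such that
\[
\ms{L_t}_{H_0^N\to H^{-N}}\leq Ce^{-\gamma t}
\]
for all $0<\eps\leq\eps(K)$ and all integers $0\leq t\leq K\log(1/\eps)$.
\end{lemm}

\begin{proof}
Take $\gamma<\gamma''<\gamma'<\gamma_1$ and use the operators of \S\ref{s:res}. Let $e=\mathcal T_01$ and $\ell_\eps(F)=\int S_\eps F\,d\mu$. The functionals $\ell_\eps$ are uniformly bounded, $\ell_\eps(e)\to1$, and $K_\eps$ preserves $\ker\ell_\eps$. By Proposition \ref{p:res},
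\begin{equation}\label{e:K0}
K_0^j=e\otimes\ell_0+\mathcal O(e^{-\gamma''jT}).
\end{equation}

Let $K^{(1)},K^{(2)},\dots$ be the independent copies of $K_\eps$ associated with consecutive time intervals of length $T$. Then
\[
K^{(j)}\cdots K^{(1)}=K^{\sharp(j)}\cdots K^{\sharp(1)}+\sum_{i=1}^j\big(K^{(j)}\cdots K^{(i+1)}K^{\flat(i)}\big)K^{\sharp(i-1)}\cdots K^{\sharp(1)} .
\]
Fix $j$. By \eqref{e:conv} and the compactness of $K_0^\flat$, the product in parentheses converges to $K_0^{j-i}K_0^\flat$ in the norm $\ms\bullet$. Proposition \ref{p:high} and \eqref{e:K0} then give
\[
K^{(j)}\cdots K^{(1)}F=\mathbf c\,e+F',\qquad(\EE\|F'\|^2)^{1/2}\leq\big(Cje^{-\gamma''jT}+o(1)\big)\|F\|,
\]
with a random scalar $\mathbf c$. If $\ell_\eps(F)=0$, applying $\ell_\eps$ shows that $|\mathbf c|\leq C\|F'\|$. So for some fixed large $j$ and all small $\eps$, the product has $\ms\bullet$-norm at most $e^{-\gamma jT}$ on $\ker\ell_\eps$.

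We iterate this bound and compose with $S_\eps$ and $\mathcal T_\eps$. For $t$ a multiple of $jT$, this proves the estimate for $L_t$ multiplied by the indicator of $\bigcap_{i\leq t}\mathcal G_i$. If $t\leq K\log(1/\eps)$, the complementary event has probability $\mathcal O(\eps^\infty)$, and the fourth moment of $\|L_t\|$ is bounded by a power of $1/\eps$. That event therefore contributes $\mathcal O(\eps^\infty)$. Other values of $t$ are reached by an independent factor which is bounded on $H^{-N}$ in mean square.
\end{proof}

For longer times the anisotropic weight cannot be used, since the noise eventually violates the cone conditions. We pass to an isotropic space, at the price of powers of $\eps$. Let $d=\dim E_s$ and $a=(2d+1)/4$.

\begin{lemm}\label{l:iso}
For $0<\gamma<\gamma_0/2$ there are $K_1,K_2\geq1$ such that for small $\eps>0$
\[
\ms{L_\tau(I-\Pi)}_{H^{-a}\to H^{-a}}\leq e^{-\gamma\tau},
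\]
where $\tau=\lceil K_1\log(1/\eps)\rceil$ and $\Pi$ is the spectral projector of $\jb D$ onto $[1,\eps^{-K_2}]$.
\end{lemm}

\begin{proof}
The operator $L_\tau^*\jb D^{-2a}L_\tau$ is pseudodifferential of order $-2a$. Its principal symbol is
\[
\mathbf s(x,\xi)=|\det d\Phi_\tau(x)|^{-1}\,|{}^Td\Phi_\tau(x)^{-1}\xi|^{-2a},
\]
with the Jacobian taken relative to $\mu$. Each of its seminorms is bounded by a polynomial in finitely many derivatives of $\Phi_\tau^{\pm1}$. This follows from the change of variables formula \cite[Theorem 18.1.17]{Ho}, applied on balls whose radius is a negative power of the norms of those derivatives. Hence the expectation is a pseudodifferential operator with seminorms at most $e^{C\tau}$. The sharp G\aa rding inequality \cite[Theorem 18.1.14]{Ho} gives
\begin{equation}\label{e:gard}
\EE\|L_\tau f\|_{H^{-a}}^2\leq\Big(\sup_{|\xi|=1}\EE\,\mathbf s\Big)\|f\|^2_{H^{-a}}+e^{C\tau}\|f\|^2_{H^{-a-1/2}} .
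\end{equation}

We estimate $\EE\,\mathbf s$ for $|\xi|=1$. As before, the complement of $\bigcap_{j\leq\tau}\mathcal G_j$ contributes $\mathcal O(\eps^\infty)$. On the intersection, the Jacobian is $1+o(1)$ and the first unit of time changes $|\xi|$ by a bounded factor.

By (N), the induced diffusion on $S^*X$ has ellipticity constant at least $c\eps$. Nash's inequality \cite{Na} then bounds its transition density at time $1$ by $C\eps^{-(2n-1)/2}\leq C\eps^{-n}$. The later steps are independent of the first, so
\[
\EE\,\mathbf s\leq C\eps^{-n}\sup_{\mathcal M}\int_{|\eta|=1}|\mathcal M\eta|^{-2a}d\eta+\mathcal O(\eps^\infty).
\]
Here $\mathcal M$ ranges over the maps of cotangent spaces induced by $\tau-1$ steps, each within $\eps^{1/3}$ of $\varphi_1$ in $C^1$.

Let $\alpha_1\geq\dots\geq\alpha_n$ be the singular values of $\mathcal M$. The annihilator of $E_u\oplus E_c$ has dimension $d$, and that of $E_u$ has dimension at least $d+1$. Each of these two bundles dominates its invariant complement. So their images under the perturbed steps stay $o(1)$-close to the bundles themselves, uniformly in time.

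Fix $\delta>0$ and consider blocks of a fixed large length. By \eqref{e:J}, the Jacobian on the first family of subspaces grows at rate at least $\gamma_0-\delta$. Vectors in the second family contract at rate at most $\delta$. Hence for small $\eps$
\[
\alpha_1\cdots\alpha_d\geq ce^{(\gamma_0-\delta)\tau},\qquad\alpha_{d+1}\geq ce^{-\delta\tau}.
\]
Since $2a=d+\frac12<n$, we can compare the sphere with the ball and drop the last $n-d-1$ coordinates, as in Falconer \cite{Fa}:
\begin{align*}
\int_{|\eta|=1}|\mathcal M\eta|^{-2a}d\eta&\leq C\int_{-1}^1\int_{\RR^d}\Big(\sum_{i\leq d+1}\alpha_i^2\eta_i^2\Big)^{-a}d\eta_1\cdots d\eta_d\,d\eta_{d+1}\\
&\leq C(\alpha_1\cdots\alpha_d)^{-1}\alpha_{d+1}^{-1/2}.
\end{align*}
Thus $\EE\,\mathbf s\leq C\eps^{-n}e^{-(\gamma_0-2\delta)\tau}+\mathcal O(\eps^\infty)$. For small $\delta$ and large $K_1$ this is at most $\frac12e^{-2\gamma\tau}$.

On the range of $I-\Pi$, the last term in \eqref{e:gard} is at most $e^{C\tau}\eps^{K_2}\|f\|^2_{H^{-a}}$. Taking $K_2$ large completes the proof.
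\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
For $\eps=0$ the theorem follows from \eqref{e:exp}, so let $\eps>0$. Take $\gamma<\gamma'<\gamma''<\gamma'''<\gamma_1$, and apply Lemmas \ref{l:short} and \ref{l:iso} with $\gamma'''$. We may assume that $N\geq a$.

We work on $H_0^{-a}$, which is preserved by $\Pi$ and by $L_t$. Let $U_j$ be the transport operator from time $(j-1)\tau$ to time $j\tau$, and put $U_j'=U_j(I-\Pi)$. Write $U_j=U_j\Pi+U_j'$ in each factor of $L_{K\tau}=U_K\cdots U_1$, and sort the terms by the first and last occurrence of $\Pi$:
\[
L_{K\tau}=U_K'\cdots U_1'+\sum_{1\leq i\leq j\leq K}U_K'\cdots U_{j+1}'\,U_j\,\big(\Pi\,U_{j-1}\cdots U_i\,\Pi\big)\,U'_{i-1}\cdots U_1' .
\]
For $i=j$ the factor in parentheses is $\Pi$.

We have $\ms{U'_j}\leq e^{-\gamma'''\tau}$ and $\ms{U_j}\leq\eps^{-C}$. The projector $\Pi$ maps $H^{-N}$ to $H^N$ with norm at most $\eps^{-C}$. So Lemma \ref{l:short} gives, for $\eps$ small depending on $K$,
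\[
\ms{\Pi\,U_{j-1}\cdots U_i\,\Pi}\leq\eps^{-C}e^{-\gamma'''(j-i)\tau}.
\]
The exponent $C$ in these bounds does not depend on $K$. By independence, and since $\tau\geq\log(1/\eps)$,
\[
\ms{L_{K\tau}}\leq K^2\eps^{-C}e^{-\gamma'''K\tau}\leq e^{-\gamma''K\tau},
\]
provided that we fix $K$ large enough.

Iterating, we obtain $\ms{L_t}\leq\eps^{-C'}e^{-\gamma''t}$ on $H_0^{-a}$ for all integers $t\geq0$. This is at most $e^{-\gamma't}$ when $t\geq K'\log(1/\eps)$, with $K'=C'/(\gamma''-\gamma')$. For smaller $t$ we use Lemma \ref{l:short} once more. Hence, uniformly for small $\eps$,
\begin{equation}\label{e:all}
\EE\|L_tf\|^2_{H^{-N}}\leq Ce^{-2\gamma't}\|f\|^2_{H^N},\qquad f\in H^N_0,\quad t=0,1,2,\dots
\end{equation}

The inclusion $H_0^{N+n}\subset H_0^N$ is Hilbert--Schmidt. Summing \eqref{e:all} over an orthonormal basis of $H_0^{N+n}$ gives
\[
\EE\|L_j\|^2_{H_0^{N+n}\to H^{-N}}\leq Ce^{-2\gamma'j}.
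\]
The transport from time $j$ to a time $t\in[j,j+1]$ is independent of $L_j$. By \eqref{e:mom}, the supremum over such $t$ of its norm on $H^{-N}$ has bounded second moment. Therefore
\[
\EE\sup_{t\geq0}e^{2\gamma t}\|L_t\|^2_{H_0^{N+n}\to H^{-N}}\leq C\sum_{j\geq0}e^{2(\gamma-\gamma')j}<\infty .
\]
This is \eqref{e:main} with $N+n$ in place of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
Theorem \ref{t:1} gives $\liminf\gamma(\eps)\geq\gamma_1$.

There is a resonance $\lambda$ with $\Im\lambda=-\gamma_1$, and $P_\eps$ has eigenvalues $\lambda(\eps)\to\lambda$. In case (a) this follows from Theorem \ref{t:2}. In case (b) it follows from \cite[Theorem 1]{DZ}, which says that for an Anosov flow the eigenvalues of $V/i+i\eps\Delta$ converge to the resonances uniformly on compact sets. We apply that result to the transpose $-V/i+i\eps\Delta$ of $P_\eps$, noting that a flow and its reversal have the same resonances.

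Let $f$ be a normalized eigenfunction for $\lambda(\eps)$. It is smooth by ellipticity, and it has mean zero because $\lambda(\eps)\neq0$. By Jensen's inequality and \eqref{e:P},
\[
\EE\Big|\int_Xf\,(\bar f\circ\Phi_t)\,d\mu\Big|^2\geq\big|\langle e^{-itP_\eps}f,f\rangle\big|^2=e^{2t\Im\lambda(\eps)} .
\]
Hence $\gamma(\eps)\leq-\Im\lambda(\eps)\to\gamma_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} A. Agresti, W. Cooperman and P. Flynn, \emph{Stability of negative-regularity mixing and applications to stochastic fluids}, arXiv:2611.03519.

\bibitem{BT} V. Baladi and M. Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier \textbf{57} (2007).

\bibitem{BFP} J. Bedrossian, P. Flynn and S. Punshon-Smith, \emph{Negative regularity mixing for random volume preserving diffeomorphisms}, arXiv:2410.19251.

\bibitem{CF} A. C\'ordoba and C. Fefferman, \emph{Wave packets and Fourier integral operators}, Comm. PDE \textbf{3} (1978).

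\bibitem{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998).

\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, \emph{Sample path properties of the stochastic flows}, Ann. Probab. \textbf{32} (2004).

\bibitem{Dr} A. Drouot, \emph{Pollicott--Ruelle resonances via kinetic Brownian motion}, arXiv:1607.03841.

\bibitem{DFG} S. Dyatlov, F. Faure and C. Guillarmou, \emph{Power spectrum of the geodesic flow on hyperbolic manifolds}, Anal. PDE \textbf{8} (2015).

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Stochastic stability of Pollicott--Ruelle resonances}, Nonlinearity \textbf{28} (2015); arXiv:1407.8531.

\bibitem{Fa} K. Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988).

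\bibitem{FT} F. Faure and M. Tsujii, \emph{Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum}, Comm. Amer. Math. Soc. \textbf{4} (2024).

\bibitem{GK} C. Guillarmou and B. K\"uster, \emph{Spectral theory of the frame flow on hyperbolic 3-manifolds}, with an appendix by C. Hadfield, arXiv:2005.08387.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{KL} G. Keller and C. Liverani, \emph{Stability of the spectrum for transfer operators}, Ann. Scuola Norm. Sup. Pisa \textbf{28} (1999).

\bibitem{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{Li} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. \textbf{159} (2004).

\bibitem{Mo} C. C. Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. \textbf{88} (1966).

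\bibitem{NW} Y. Nakano and J. Wittsten, \emph{On the spectra of quenched random perturbations of partially expanding maps on the torus}, arXiv:1404.0147.

\bibitem{Na} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958).

\bibitem{NZ} S. Nonnenmacher and M. Zworski, \emph{Decay of correlations for normally hyperbolic trapping}, Invent. Math. \textbf{200} (2015).

\bibitem{TaZ} Z. Tao and M. Zworski, \emph{Optimal enhanced dissipation for contact Anosov flows}, arXiv:2311.01000.

\bibitem{Ts} M. Tsujii, \emph{Quasi-compactness of transfer operators for contact Anosov flows}, Nonlinearity \textbf{23} (2010).

\bibitem{TsZ} M. Tsujii and Z. Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891.

\end{thebibliography}

\end{document}
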